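# Magnetic energy and the hyperbolic volume of knots in Euclidean space, on the 3-sphere and in hyperbolic 3-space

Claude

*Autonomous unpublished manuscript*

Helicity bounds the energy of a magnetic field from below. Dennis DeTurck and Herman Gluck (2010) carried this bound, together with the formula LINK = TWIST + WRITHE, to the 3-sphere and to hyperbolic 3-space. That formula also shows where the bound fails. Twist can cancel writhe, so a flux tube of any knot type can have zero helicity.

In this paper we prove that in all three spaces the energy of a knotted or linked flux tube is bounded below by the *hyperbolic volume of the link complement*, whatever the shape of the tube and whatever the field inside it. The bound has the best possible order of growth, and it determines the least energy of a large class of alternating knots up to a constant factor. The same method shows that hyperbolic volume gives a lower bound for the asymptotic crossing number of Freedman and He.

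The sections are as follows. The first reviews earlier work and the second states the results.

1. Helicity and energy of flux tubes in $\mathbb R^3$, $S^3$ and $H^3$.
2. Energy, crossing number and hyperbolic volume.
3. Proof scheme.
4. Some branched covers of $S^3$.
5. An upper bound for hyperbolic volume.
6. Proof of the energy bound: counting in cubes.
7. Proof of the energy bound: from fields to curves.
8. Proof of the crossing number bound.
9. Least energy and conformal modulus of alternating knots.

The letter $C$ denotes a universal constant, whose value may change from line to line.

## 1. Helicity and energy of flux tubes in $\mathbb R^3$, $S^3$ and $H^3$

Let $L$ be a link in $\mathbb R^3$, $S^3$ or $H^3$. A *tube* of type $L$ is a union $T=T_1\cup\dots\cup T_r$ of disjoint, smoothly embedded, closed solid tori whose cores form $L$. We orient the cores, so that each oriented closed curve in $T_j$ has an integer *degree*.

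A *field in $T$* is a vector field $\mathbf v$ of class $L^{3/2}$ which vanishes outside $T$ and is divergence-free on the whole space in the sense of distributions. Smooth divergence-free fields on $T$ which are tangent to $\partial T$ are examples. The *flux* through $T_j$ is
$$\Phi_j=\int_{T_j}\mathbf v\cdot\nabla\theta_j\,d\mathrm{vol},$$
where $\theta_j\colon T_j\to\mathbb R/\mathbb Z$ is any smooth map of degree one on the core. When a perfectly conducting incompressible fluid carries the field along, the link type, the fluxes and the volume of $T$ do not change.

Besides the usual energy $\int|\mathbf v|^2$, we use
$$E(\mathbf v)=\int|\mathbf v|^{3/2}\,d\mathrm{vol}.$$
Identify $\mathbf v$ with the closed 2-form $\iota_{\mathbf v}\,d\mathrm{vol}$. Then $E$ and the fluxes are conformally invariant. Since $\mathbb R^3$ and $H^3$ embed conformally in $S^3$, we may assume in all statements about $E$ that $T\subset\mathbb R^3\subset S^3$.

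Vladimir Arnold (1974) observed that the helicity $\mathrm H(\mathbf v)$ obstructs the relaxation of energy. DeTurck and Gluck proved in all three spaces that $|\mathrm H(\mathbf v)|\le N(R)\int|\mathbf v|^2$, with an explicit $N(R)$ depending only on the volume of the domain. For a single tube filled by closed parallel field lines, however,
$$\mathrm H(\mathbf v)=\Phi^2\,(\mathrm{Tw}+\mathrm{Wr});$$
see Moffatt and Ricca (1992). This vanishes when the field lines follow the Seifert framing.

Michael Freedman (1988) showed that knotting obstructs relaxation even then. Keith Moffatt (1990) proposed the least energy of a flux tube as an invariant of its knot type. The basic quantitative result is due to Freedman and Zheng-Xu He (1991), who introduced the *asymptotic crossing number*
$$\mathrm{ac}(K)=\inf\frac{\mathrm{Ov}(A,B)}{pq}.$$
Here $A$ and $B$ range over disjoint simple closed curves of degrees $p,q>0$ inside a tube of type $K$. The number $\mathrm{Ov}(A,B)$ is the least number of crossings of $A$ over $B$ in a diagram of $A\cup B$. Freedman and He proved that
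$$E(\mathbf v)\ge(16/\pi)^{1/4}\,|\Phi|^{3/2}\,\mathrm{ac}(K)^{3/4}
\qquad\text{and}\qquad \mathrm{ac}(K)\ge2\,\mathrm{genus}(K)-1.\tag{1.1}$$
Clearly $\mathrm{ac}(K)$ is at most the crossing number $\mathrm{cr}(K)$, and they conjectured equality. See also Cantarella, Kusner and Sullivan (2002).

These inequalities have two limitations. The second gives the same bound for all knots of genus one. The first can never give more than a constant times $\mathrm{cr}(K)^{3/4}$.

## 2. Energy, crossing number and hyperbolic volume

For a hyperbolic link $L$, let $\mathrm{Vol}(L)$ be the volume of the complete hyperbolic metric on $S^3-L$. In general, let it be the sum of the volumes of the hyperbolic pieces in the geometric decomposition of $S^3-L$. Let $v_3=1.0149\ldots$ be the volume of the regular ideal tetrahedron.

**Theorem 2.1.** ENERGY AND HYPERBOLIC VOLUME. *Let $\mathbf v$ be a field with nonzero fluxes in a tube of type $L$ in $\mathbb R^3$, $S^3$ or $H^3$. Then*
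$$\mathrm{Vol}(L)\le C\sum_j\frac1{|\Phi_j|^{3/2}}\int_{T_j}|\mathbf v|^{3/2}\,d\mathrm{vol}.$$

Hölder's inequality converts this into a bound for the usual energy.

**Corollary 2.2.** *If $|\Phi_j|\ge\Phi>0$ for all $j$, and the tube has volume $V$, then*
$$\int|\mathbf v|^2\,d\mathrm{vol}\ \ge\ \frac{\Phi^2\,\mathrm{Vol}(L)^{4/3}}{C\,V^{1/3}}.$$

The right-hand side is unchanged by volume-preserving diffeomorphisms, so it bounds the energy throughout any ideal relaxation.

**Theorem 2.3.** ASYMPTOTIC CROSSING NUMBER AND HYPERBOLIC VOLUME. *For every knot $K$,*
$$\mathrm{Vol}(K)\le12\,v_3\,\mathrm{ac}(K).$$
*In particular, every satellite $S$ of $K$ with winding number $d$ satisfies*
$$\mathrm{cr}(S)\ge\frac{d^2\,\mathrm{Vol}(K)}{12\,v_3}.$$

Let $\mathcal E(K)$ be the infimum of $E(\mathbf v)$ over all tubes of type $K$ and all fields of unit flux in them. Following Freedman and He, define the *conformal modulus* of a solid torus by $m(T)=\inf\int_T|\nabla\theta|^3$, where $\theta\colon T\to\mathbb R/\mathbb Z$ has degree one. Let $m(K)$ be the supremum of $m(T)$ over tubes of type $K$.

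**Theorem 2.4.** LEAST ENERGY AND MODULUS. *For every nontrivial knot $K$,*
$$C^{-1}\,\mathrm{Vol}(K)\ \le\ \mathcal E(K)=m(K)^{-1/2}\ \le\ C\,\mathrm{cr}(K).$$
*If $K$ is hyperbolic and has a prime alternating diagram without bigons, then*
$$C^{-1}\,\mathrm{cr}(K)\le\mathcal E(K)\le C\,\mathrm{cr}(K).$$

**Example.** Let $K$ be a Whitehead double of the connected sum of $s$ figure-eight knots. It has genus one, so (1.1) gives $\mathrm{ac}(K)\ge1$. But $\mathrm{Vol}(K)\ge2sv_3$. Hence $\mathrm{ac}(K)\ge s/6$ and $\mathcal E(K)\ge s/C$.

**Example.** Let $K$ be the closure of the 3-braid $(\sigma_1\sigma_2^{-1})^s$, with $s\ge4$ prime to 3. Its standard diagram is prime, alternating and free of bigons, and $K$ is hyperbolic by Menasco (1984). Its volume is comparable to $s$ (see section 9). It can be tied with a round tube of radius one and length at most $Cs$. So the powers of $\mathrm{Vol}(L)$ in Theorem 2.1 and Corollary 2.2 cannot be raised. Here $\mathcal E(K)$ is comparable to $s$, whereas (1.1) gives $s^{3/4}$.

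**Remarks.**

- A linear bound for volume in terms of the ordinary crossing number goes back to Colin Adams (1983). Applied to a satellite, it gives no factor $d^2$. That factor is what is needed to pass from curves to fields.
- Marc Lackenby (2014) proved that $\mathrm{cr}(S)\ge10^{-13}\mathrm{cr}(K)$ for all satellites. Sam Ketchell (2026) gave a bound which takes account of the wrapping number.
- Misha Gromov and Larry Guth (2012) used hyperbolic branched covers to estimate the conformal length of a knot. Their hypothesis controls the knot itself. Ours gives no direct control of a core or of the boundary of the tube.
- By Theorem 2.1 and the theorem of Jørgensen and Thurston (Thurston, 1979), the complements of all hyperbolic knots with $\mathcal E(K)$ below a given bound are Dehn fillings of finitely many manifolds. We do not prove that there are only finitely many such knots, and we do not bound $\mathrm{cr}(K)$ in terms of $\mathrm{ac}(K)$ in general.

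## 3. Proof scheme

If some typical field line were a core of the tube, we could triangulate its complement and count tetrahedra. In general we can extract from the field only a closed curve $A$ of some large degree $p$. Its complement is far too complicated, because each strand of $A$ ought to count with weight $1/p$.

The first step is to make this weight an actual fraction. In section 4 we construct a cover of $S^3$, branched over $A$, in which only one sheet in $p$ branches along any given strand. The complement of the branching curves still maps to the exterior of $L$ with full degree.

The second step is to do the same for another curve $B$ of degree $q$, and to take the fiber product of the two covers. Where a strand of $A$ passes near a strand of $B$, exactly one sheet in $pq$ branches along both. We have no such control where two strands of $A$ pass near each other.

The third step shows that these encounters do not matter. In section 5 we prove that a region which sees only one of the two curves contributes to the hyperbolic volume only through its boundary, however complicated it may be inside.

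It then remains to count the places where both curves are seen. Counting in dyadic cubes gives Theorem 2.1. Counting in a diagram gives Theorem 2.3.

## 4. Some branched covers of $S^3$

Volume is additive over the split factors of a link, and it vanishes for the unknot. So we assume from now on that $L$ is not split and is not the unknot. Then
$$X=S^3-\operatorname{int}T$$
is an aspherical Haken manifold with incompressible boundary.

Let $A=A_1\cup\dots\cup A_r$, where $A_j\subset\operatorname{int}T_j$ is a tame simple closed curve of degree $p_j>0$.

**Proposition 4.1.** *There are a closed oriented 3-manifold $M_A$, a branched covering $\pi_A\colon M_A\to S^3$ of finite degree $n_A$, a union $\Lambda_A$ of components of $\pi_A^{-1}(A)$, and a map $f_A\colon M_A-\Lambda_A\to X$ such that:*

1. *$\pi_A$ is a local homeomorphism outside $\Lambda_A$;*
2. *$f_A=\pi_A$ on $\pi_A^{-1}(X)$;*
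3. *for each $x\in A_j$, the local degrees of $\pi_A$ at the points of $\Lambda_A$ over $x$ add up to $n_A/p_j$.*

*Proof.* We glue covers along tori, in the manner of Hempel (1987). Let $\mu_j,\lambda_j$ be a meridian and longitude of $T_j$.

Emily Hamilton (2001) proved that every abelian subgroup of the fundamental group of a Haken 3-manifold is an intersection of subgroups of finite index. Hence $\pi_1X$ has a finite quotient in which, for every $j$, none of $\lambda_j,\dots,\lambda_j^{p_j-1}$ lies in the image of $\langle\mu_j,\lambda_j^{p_j}\rangle$. Let $X_A\to X$ be the corresponding regular cover. Each of its boundary tori over $\partial T_j$ corresponds to a subgroup
$$\Gamma=\langle\mu_j^{\,e},\ \mu_j^{\,k}\lambda_j^{\,h}\rangle,\qquad e,h>0,\quad p_j\mid h.$$

Let $T'$ be the $h$-fold cyclic cover of $T_j$. The preimage of $A_j$ in $T'$ has $p_j$ components. Each has degree one in $T'$ and covers $A_j$ exactly $h/p_j$ times. Choose one of them and call it $A'$.

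Since $A'$ generates $H_1(T')$, excision and duality show that
$$H_1(\partial T')\to H_1(T'-A')$$
is an isomorphism. It takes $\mu_j$ to a meridian of $A'$. Because $\partial T'$ is a $K(\mathbb Z^2,1)$, there is a retraction $T'-A'\to\partial T'$.

The quotient of $\pi_1\partial T'=\langle\mu_j,\lambda_j^h\rangle$ by $\Gamma$ is cyclic of order $e$, generated by $\mu_j$. So the cover of $\partial T'$ defined by $\Gamma$ extends to an $e$-fold cyclic cover $T''\to T'$ branched along $A'$.

Glue a copy of the appropriate $T''$ to each boundary torus of $X_A$. This gives $M_A$. Let $\Lambda_A$ consist of the curves lying over the chosen curves $A'$, even when $e=1$. On $T''-\Lambda_A$, define $f_A$ as the composition
$$T''-\Lambda_A\to T'-A'\to\partial T'\to\partial T_j.$$
Statements (1) and (2) are now clear.

The map $T''\to T_j$ has degree $he$. Over a point of $A_j$ it has $h/p_j$ points of $\Lambda_A$, each of local degree $e$. This proves (3). ∎

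Let $B$ be a second such system of curves, disjoint from $A$, with degrees $q_j>0$. Form the fiber product
$$M=\{(x,y)\in M_A\times M_B:\ \pi_A(x)=\pi_B(y)\}.$$
Since $A\cap B=\varnothing$, this is a closed oriented 3-manifold, possibly disconnected. The projection $\pi\colon M\to S^3$ is a branched covering of degree $n=n_An_B$.

We call the preimages of $\Lambda_A$ and $\Lambda_B$ in $M$ the *$A$-active* and *$B$-active* curves. Remove very thin open tubular neighborhoods of the active curves, and call what remains $N$. We then have two maps
$$f_A,\ f_B\colon N\to X.$$
Both restrict to the covering projection on $X'=\pi^{-1}(X)$.

**Definition.** A connected space $U$ with a map to $N$ is *$A$-trivial* if $f_A$ kills $\pi_1U$, and *$B$-trivial* if $f_B$ kills $\pi_1U$. It is *trivial* if it is one or the other.

In particular, $U$ is $A$-trivial if its image in $M_A$ lies in a simply connected subset of $M_A-\Lambda_A$.

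## 5. An upper bound for hyperbolic volume

Let $Z\subset N$ be a triangulated 2-dimensional polyhedron which meets $\partial N$ in a graph. Suppose that cutting $N$ along $Z$ produces compact connected 3-manifolds, which we call *blocks*. We allow two triangles to share more than one edge or vertex.

Let $|Z|$ be the number of triangles of $Z$, leaving out

- those which have an edge in $\pi^{-1}(T)$, and
- those in components of $Z$ which are 2-spheres.

**Proposition 5.1.** *If every block is trivial, then*
$$n\,\mathrm{Vol}(L)\le2\,v_3\,|Z|.$$

We need a standard description of volume by a bounded cocycle. Let $\mathcal P$ be the set of boundary planes of the universal cover $\widetilde X$. Fix an equivariant function $\kappa\colon\widetilde X\to\mathcal P$ which sends each boundary point to the plane containing it. No continuity is required.

An invariant alternating function $\omega$ on $\mathcal P^4$ defines a singular cochain $\kappa^*\omega$ on $X$, by evaluation on the vertices of lifted simplices. This cochain vanishes on $\partial X$.

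**Lemma 5.2.** *For each $\varepsilon>0$ there is an invariant alternating cocycle $\omega\colon\mathcal P^4\to\mathbb R$ such that*
$$|\omega|\le v_3+\varepsilon\qquad\text{and}\qquad\langle\kappa^*\omega,[X,\partial X]\rangle=\mathrm{Vol}(L).$$

*Proof.* When $L$ is hyperbolic, $\mathcal P$ is the set of cusp points at infinity, and $\omega$ is the signed volume of an ideal tetrahedron.

In general, $\mathrm{Vol}(L)$ is $v_3$ times the simplicial volume of $(X,\partial X)$, by Thurston (1979), Soma (1981) and Gromov (1982). We use three facts about bounded cohomology, which can be found in Frigerio (2017), Chapters 4, 5 and 7.

First, by duality, there is a class $c\in H_b^3(X,\partial X)$ of norm at most $v_3$ which evaluates to $\mathrm{Vol}(L)$.

Second, the stabilizers of elements of $\mathcal P$ are amenable. So the bounded invariant alternating cochains on $\mathcal P$ compute $H_b^*(X)$ isometrically, by way of $\kappa^*$. The image of $c$ in $H_b^3(X)$ is therefore represented by some $\kappa^*\omega$ with $|\omega|\le v_3+\varepsilon$.

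Third, $H_b^2(\partial X)=0$, so $H_b^3(X,\partial X)\to H_b^3(X)$ is injective. Hence $\kappa^*\omega$ represents $c$. ∎

*Proof of Proposition 5.1.* We first extend the cocycle from $X'$ to $N$. The construction by medians in a tree is taken from the proof of Gromov's additivity theorem by Bucher, Burger, Frigerio, Iozzi, Pagliantini and Pozzetti (2014).

Work in one component of $N$ at a time, and let $\widetilde N$ be its universal cover. The map $f_A$ restricts to a covering on $X'$. So the fundamental group of each component of $X'$ injects into that of $N$, and each component of the preimage of $X'$ in $\widetilde N$ is a copy of $\widetilde X$.

The boundary planes of these copies cut $\widetilde N$ into pieces, and the dual graph is a tree. It has *$X$-vertices*, for the copies of $\widetilde X$, and *$T$-vertices*, for the other pieces. At an $X$-vertex $\xi$, the edges correspond to the elements of $\mathcal P$. Thus $\omega$ defines a function $\omega_\xi$ on quadruples of edges at $\xi$. This involves no choice, since $\omega$ is invariant.

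For a $T$-vertex $t$, let $[t]_\xi$ be the edge at $\xi$ pointing toward $t$. Put
$$\widehat\omega(t_0,t_1,t_2,t_3)=\sum_\xi\omega_\xi\bigl([t_0]_\xi,[t_1]_\xi,[t_2]_\xi,[t_3]_\xi\bigr).$$
Three $T$-vertices determine three different edges at $\xi$ only if $\xi$ is their median. So at most one term is nonzero, and $\widehat\omega$ is an invariant alternating cocycle.

Next assign a $T$-vertex $\tau(x)$ to each $x\in\widetilde N$. If $x$ lies over $T$, take the piece containing $x$. If $x$ lies in a copy of $\widetilde X$, take the piece on the other side of the plane $\kappa(x)$.

The cochain $\tau^*\widehat\omega$ descends to a cocycle on $N$. It vanishes on simplices lying over $T$, and hence on $\partial N$. On simplices in $X'$ it is the pullback of $\kappa^*\omega$. Adding over the components of $N$, we obtain
$$\langle\tau^*\widehat\omega,[N,\partial N]\rangle=n\,\mathrm{Vol}(L).\tag{5.3}$$

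Now let $U$ be a block, say an $A$-trivial one. Choose a lift of its universal cover to $\widetilde N$, and let $H$ be the image of $\pi_1U$ in the deck group. Then *$H$ acts freely on the $X$-vertices*. Indeed, $f_A$ kills $H$, but is injective on the stabilizer of every $X$-vertex.

We can therefore choose an edge $s_\xi$ at each $X$-vertex, equivariantly under $H$. Define
$$\eta(t_0,t_1,t_2)=\sum_\xi\omega_\xi\bigl(s_\xi,[t_0]_\xi,[t_1]_\xi,[t_2]_\xi\bigr).$$
Again at most one term is nonzero. The cocycle identity for $\omega$ gives $\delta\eta=\widehat\omega$. So $\tau^*\eta$ descends to a cochain $\eta_U$ on $U$ with
$$\delta\eta_U=\tau^*\widehat\omega,\qquad|\eta_U|\le v_3+\varepsilon.$$
If a triangle has an edge lying over $T$, then two of its lifted vertices have the same value of $\tau$. Hence $\eta_U$ vanishes on that triangle.

For each block choose a relative fundamental cycle $z_U$ whose boundary consists of triangles of $Z$ and a chain in $\partial N$. The sum of the $z_U$ represents $[N,\partial N]$. By (5.3),
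$$n\,\mathrm{Vol}(L)=\sum_U\eta_U(\partial z_U).$$
Each triangle of $Z$ appears twice on the right. The chains in $\partial N$ contribute nothing, and neither do the triangles with an edge over $T$.

Finally, a spherical component of $Z$ lifts to a sphere $S$ in $\widetilde N$. Its contribution is $(\eta-\eta')(\tau_*S)$, where $\eta$ and $\eta'$ are the primitives of $\widehat\omega$ belonging to its two sides. Their difference is a cocycle on the full simplex spanned by the $T$-vertices, and that simplex is acyclic. So this contribution is zero.

Thus $n\,\mathrm{Vol}(L)\le2(v_3+\varepsilon)|Z|$, and we let $\varepsilon\to0$. ∎

## 6. Proof of the energy bound: counting in cubes

Let $A$ and $B$ be as in section 4, and suppose they are polygonal. Let $Q_0\subset\mathbb R^3$ be a cube containing $T$ in its interior. We assume general position: the faces of all dyadic subcubes of $Q_0$ meet $A\cup B$ transversely, away from the vertices of the polygons and the edges of the cubes.

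For each dyadic cube $Q\subseteq Q_0$, let $Y_Q$ be the union of the boundaries of its eight children. It consists of 36 squares. Put
$$a_Q=\sum_j\frac{\#(A_j\cap Y_Q)}{p_j},\qquad b_Q=\sum_j\frac{\#(B_j\cap Y_Q)}{q_j}.$$

**Proposition 6.1.**
$$\mathrm{Vol}(L)\le C\sum_Q\bigl(a_Q\min(1,b_Q)+b_Q\min(1,a_Q)\bigr).$$

**Setting up for the proof.** Choose $g$ so large that no cube of generation $g$ meets both $A$ and $B$.

For each cube $Q$ of earlier generation, thicken $Y_Q$ to a *shell* $F_Q$ as follows. Let $Q'$ run over $Q$ and its eight children, and attach the nine collars $\partial Q'\times[0,1]$ to $Y_Q$ along $\partial Q'\times\{0\}$. Extend $A$ and $B$ across the collars as product arcs. The shell is a simply connected 3-manifold with nine boundary spheres.

Inserting collars does not change the pair $(S^3,A\cup B)$ up to homeomorphism. So $S^3$ is divided into *pieces*: the shells, the cubes of generation $g$, and the exterior of $Q_0$. The pieces are simply connected, and they are glued along spheres in the pattern of a tree.

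A *cell* is a component of the preimage in $M$ of a piece. Call a cell

- *red* if it meets no $A$-active curve,
- *blue* if it meets an $A$-active curve but no $B$-active curve,
- *mixed* if it meets active curves of both kinds.

Mixed cells occur only over shells.

The projection $M\to M_A$ is a branched covering, so it maps each cell onto a component of the preimage of the same piece in $M_A$. The cell meets an $A$-active curve exactly when that component meets $\Lambda_A$. The same holds for $B$.

**Lemma 6.2.** *The part in $N$ of a connected union of red cells is $A$-trivial, and that of a connected union of blue cells is $B$-trivial. A red cell and a blue cell meet only along 2-spheres which miss the active curves.*

*Proof.* The image of a red cell in $M_A$ is an unbranched cover of a simply connected piece, and hence a copy of that piece. Such a copy has just one boundary sphere over each boundary sphere of the piece. So the adjacency graph of a connected union of these copies immerses into a tree, and is itself a tree. The union is therefore simply connected, and it misses $\Lambda_A$. The argument for blue cells is the same.

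A common boundary component of a red cell and a blue cell meets no active curve. It is thus an unbranched cover of a sphere. ∎

**Lemma 6.3.** *Let $d_Q$ be the total degree of the mixed cells over $F_Q$. Let $k_Q$ be the sum of the local degrees of $\pi$ at the active points of these cells lying over $Y_Q$. Then*
$$d_Q\le k_Q\le n\bigl(a_Q\min(1,b_Q)+b_Q\min(1,a_Q)\bigr).$$

*Proof.* Let $\alpha n_A$ be the total degree of those components of $\pi_A^{-1}(F_Q)$ which meet $\Lambda_A$. Define $\beta n_B$ similarly. We claim that $\alpha\le a_Q$.

The space $F_Q-A$ deformation retracts to $Y_Q-A$. Build $Y_Q$ one square at a time, in the following order: the bottom squares, the lower vertical squares, the middle squares, the upper vertical squares, the top squares. Each new square meets the earlier ones in a connected set. By van Kampen's theorem, $\pi_1(F_Q-A)$ is generated by meridians, one for each point of $A\cap Y_Q$.

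Each of these meridians comes with a path from the base point to $A$. Mark a point in the fiber of $\pi_A$ if the lift of one of these paths, starting there, ends on $\Lambda_A$. By Proposition 4.1(3), at most $a_Qn_A$ points are marked. An unmarked point is fixed by every generator, and it lies in a component of degree one which misses $\Lambda_A$. This proves the claim.

Thus $\alpha\le\min(1,a_Q)$, and likewise $\beta\le\min(1,b_Q)$.

The union of the mixed cells is the fiber product of the two sets of components just considered. Hence
$$d_Q=n\alpha\beta\qquad\text{and}\qquad k_Q=n(a_Q\beta+b_Q\alpha),$$
and the lemma follows. ∎

**Lemma 6.4.** *The parts in $N$ of the mixed cells can be cut into balls by a polyhedron which contains the boundary surfaces of these cells and has at most $C\sum_Q(d_Q+k_Q)$ triangles.*

*Proof.* Fix a generic direction in each of the three coordinate planes. On each face of a cube $Q'$, draw a segment in the chosen direction from each point of $A\cup B$ to the boundary of that face. These segments are disjoint.

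A *slit* is a lift of such a segment to $M$ which starts at an active point. The number of slits in a lifted face starting at a given active point is the local degree there.

On the preimage of $\partial Q'$, let $G_{Q'}$ be the graph formed by the slits and all lifts of the twelve edges of $Q'$. This graph cuts the surface into discs. To see this, start at a point of a lifted face which is not on a slit, and travel against the chosen direction. The path lifts all the way to the boundary of the face without meeting an active point or a slit. This deformation retracts each complementary region onto a lift of an arc.

In each mixed cell over $F_Q$, take the union of

- its boundary surfaces,
- the preimage of $Y_Q$, and
- the walls $G_{Q'}\times[0,1]$ in the preimages of the nine collars.

This union cuts the cell into products of a disc with an interval. That remains true when the thin tubes about the active curves are removed. Two adjacent mixed cells induce the same graph on their common boundary.

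It remains to count. Over $Y_Q$ the nine graphs are superimposed. A slit in a face of $Q$ passes through at most three small squares, and its first portion is a slit in a small square. Slits in the same plane are parallel, so they do not cross.

The resulting cell structure over $F_Q$ therefore has at most $C(d_Q+k_Q)$ edges. All its faces are discs, and a bounded number of faces meet along each edge. Barycentric subdivision gives the required triangulation. ∎

*Proof of Proposition 6.1.* Let $Z$ be the polyhedron of Lemma 6.4, together with the spheres along which red cells meet blue cells. These spheres are components of $Z$, so they do not count toward $|Z|$.

Every block is a ball or comes from a connected union of cells of one color. By Lemma 6.2, every block is trivial. Proposition 5.1 gives
$$n\,\mathrm{Vol}(L)\le C\sum_Q(d_Q+k_Q).$$
Now apply Lemma 6.3 and divide by $n$. ∎

## 7. Proof of the energy bound: from fields to curves

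Let $\mathbf v$ be as in Theorem 2.1, with $T\subset\mathbb R^3$. Dividing by $\Phi_j$ on $T_j$, we may assume that all fluxes are one.

Enlarge $T$ slightly and convolve $\mathbf v$ with a mollifier. This preserves the fluxes and does not increase $E(\mathbf v)$. So we may also assume that $\mathbf v$ is smooth and supported in $\operatorname{int}T$. For small $h>0$, put
$$\rho(x)=\max\{|\mathbf v(y)|:\ |y-x|\le3h\}.$$

Replacing a field by random closed curves is an idea of Arnold (1974) and of Freedman and He. A lattice version suffices here.

**Lemma 7.1.** *For small $h$ there are random simple closed polygons $A_j\subset\operatorname{int}T_j$, of random degrees $p_j>0$, such that for every square $D$ parallel to a coordinate plane,*
$$\mathbb E\sum_j\frac{\#(A_j\cap D)}{p_j}\le2\int_D\rho\,d\mathrm{area}.$$

*Proof.* For an edge $e$ of the lattice $h\mathbb Z^3$, let $w(e)$ be the flux of $\mathbf v$ through the dual square. Orient $e$ so that $w(e)\ge0$.

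Since $\mathbf v$ is divergence-free, $w$ is a real 1-cycle. For small $h$ its support lies well inside $T$. Its part in $T_j$ is a finite sum $\sum t_\sigma\sigma$ of directed simple cycles, with $t_\sigma>0$. Moreover,
$$\sum_\sigma t_\sigma\deg\sigma=\sum_{e\subset T_j}w(e)\int_ed\theta_j$$
tends to $\int_{T_j}\mathbf v\cdot\nabla\theta_j=1$ as $h\to0$, by comparison with Riemann sums. So it is at least $1/2$ for small $h$.

Choose one of the cycles $\sigma$ of positive degree, with probability proportional to $t_\sigma\deg\sigma$. For each edge $e$,
$$\mathbb E\left[\frac{\mathbf 1_{e\subset\sigma}}{\deg\sigma}\right]\le2w(e).$$
Do this for each $j$, and translate the chosen cycles by an independent vector uniformly distributed in $[0,h]^3$. The result is $A$.

The translated lattice edges cross the plane of $D$ with mean density $h^{-2}$. An edge whose translate crosses at $x$ has $w(e)\le h^2\rho(x)$. This gives the stated bound. ∎

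*Proof of Theorem 2.1.* Suppose $T\subset(0,R)^3$, and let $Q_0=[0,2R]^3-z$, where $z\in[0,R]^3$.

Choose $A$ as in Lemma 7.1, and let $B$ be an independent copy. Almost surely they are disjoint and in general position. The common mean of $a_Q$ and $b_Q$ is at most $2\int_{Y_Q}\rho$. Take expectations in Proposition 6.1. Independence and the concavity of $\min(1,\cdot)$ give
$$\mathrm{Vol}(L)\le C\sum_Q\psi\Bigl(\int_{Y_Q}\rho\Bigr),\qquad\psi(a)=\min(a,a^2).\tag{7.2}$$

Let $Q$ have side $\ell$, so that $Y_Q$ has area $9\ell^2$. Write $\int_{Y_Q}\rho=a'+a''$, where $a'$ is the contribution from the set where $\rho\le\ell^{-2}$. By the Cauchy–Schwarz inequality,
$$\psi(a'+a'')\le4a'^2+2a''\le36\int_{Y_Q}\min(\rho,\ell^2\rho^2)\,d\mathrm{area}.$$

For cubes of side $\ell$, the sets $Y_Q$ lie in three families of parallel planes with spacing $\ell/2$. Almost every point of these planes is covered at most twice. Averaging (7.2) over $z$, we obtain
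$$\mathrm{Vol}(L)\le C\int_{\mathbb R^3}\ \sum_\ell\min\Bigl(\frac\rho\ell,\ \ell\rho^2\Bigr)\,d\mathrm{vol},$$
where $\ell$ runs over the dyadic side lengths.

At a point where $\rho>0$, split the sum at $\ell=\rho^{-1/2}$. Each part is a geometric series with sum at most $2\rho^{3/2}$. Hence
$$\mathrm{Vol}(L)\le C\int\rho^{3/2}\,d\mathrm{vol}.$$
As $h\to0$, the integral tends to $E(\mathbf v)$. This completes the proof of Theorem 2.1. ∎

## 8. Proof of the crossing number bound

Let $K$ be a nontrivial knot. Let $A$ and $B$ be disjoint curves of degrees $p,q>0$ inside a tube $T$ of type $K$. Take a diagram of $A\cup B$ with $k$ crossings of $A$ over $B$. We must show that
$$\mathrm{Vol}(K)\le\frac{12\,v_3\,k}{pq}.$$

Enclose these $k$ crossings in small balls $O_1,\dots,O_k$. At every other crossing between the two curves, $B$ is on top. So outside the balls we can push $A$ below the projection sphere and $B$ above it.

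This divides $S^3$ into the balls $O_i$, a ball $U^-$ disjoint from $B$, and a ball $U^+$ disjoint from $A$. The balls $U^-$ and $U^+$ meet in a sphere with $k$ holes, which we call $\Sigma$.

The boundary circle $\gamma_i$ of $\Sigma$ divides $\partial O_i$ into two discs. The disc $D_i^-\subset\partial U^-$ contains the two endpoints of the arc of $A$. The disc $D_i^+\subset\partial U^+$ contains those of the arc of $B$.

Inside $O_i$, a disc $\Delta_i$ separates the two arcs. Its boundary passes below the endpoints of $A$ and above those of $B$, while $\gamma_i$ does the opposite. So these two circles cross four times.

Shrink the two halves of $O_i$ toward their arcs, by an isotopy fixing $A\cup B$. Then $O_i$ consists of two balls in $\operatorname{int}T$ joined by a cylinder, which may leave $T$. We take $\Delta_i$ to be one end of the cylinder. The circle $\gamma_i$ is now an octagon, in which four *long* edges along the cylinder alternate with four *short* edges in $T$.

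Call a component of $\pi^{-1}(O_i)$ *mixed* if it meets active curves of both kinds. In $M_A$, each component over $O_i$ is a cyclic cover branched along the single unknotted arc of $A$. Those which meet $\Lambda_A$ have total degree $n_A/p$. The analogous statement holds for $B$. Therefore
$$\text{the mixed components over each }O_i\text{ have total degree }\frac n{pq}.\tag{8.1}$$

We now divide $N$ into trivial blocks.

- Adjoin to $\pi^{-1}(U^-)$ the components over the $O_i$ which miss the $B$-active curves. The image of this set in $M_B$ consists of disjoint copies of $U^-$, with copies of the $O_i$ attached along one disc each. Its components are simply connected and miss $\Lambda_B$. So these blocks are $B$-trivial.
- Adjoin the other non-mixed components to $\pi^{-1}(U^+)$. They miss the $A$-active curves, so the resulting blocks are $A$-trivial for the same reason.
- Cut each mixed component along the preimage of $\Delta_i$. Each resulting block lies over a ball which misses $A$ or misses $B$, so it is trivial.

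Let $Z$ be the polyhedron separating these blocks.

Since $\Sigma\subset U^-\cap U^+$, both coverings are trivial over $\Sigma$. So $Z$ contains $n$ copies of $\Sigma$. A boundary circle of such a copy which lies on a non-mixed component is capped off in $Z$ by an unbranched lift of $D_i^+$ or $D_i^-$.

After capping, each copy is a sphere with some number $s$ of octagonal holes. By (8.1), the numbers $s$ add up to $nk/(pq)$. A copy with $s=0$ is a spherical component of $Z$, and does not count.

If $s\ge1$, cut off $4s$ triangles, each bounded by a short edge, the next long edge and a new diagonal. These triangles have an edge over $T$, and do not count. What remains is a sphere with $s$ square holes. By Euler's formula it has a triangulation with $6s-4$ triangles and no new vertices.

The rest of $Z$ lies over the spheres $\partial O_i$ and the discs $\Delta_i$. The long edges divide the side of each cylinder into four rectangles. A diagonal cuts each rectangle into two triangles, each with an edge in $T$. Everything else lies entirely over $T$. So none of this counts.

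Thus $|Z|\le6nk/(pq)$, and Proposition 5.1 gives the required inequality.

For the last statement of Theorem 2.3, assume $d\ne0$. Take $A=S$ in a minimal diagram, and let $B$ be a nearby blackboard parallel. Then $p=q=|d|$ and $k=\mathrm{cr}(S)$. This completes the proof of Theorem 2.3. ∎

## 9. Least energy and conformal modulus of alternating knots

We first recall the duality between energy and modulus.

**Lemma 9.1.** $\mathcal E(K)=m(K)^{-1/2}$.

*Proof.* If $\mathbf v$ has unit flux in $T$, then $1=\int\mathbf v\cdot\nabla\theta$ for every $\theta$ of degree one. Hölder's inequality gives $E(\mathbf v)\ge m(T)^{-1/2}$.

Conversely, $m(T)^{1/3}$ is the distance in $L^3(T)$ from $\nabla\theta$ to the space of gradients of smooth real functions. By the Hahn–Banach theorem there is a $\mathbf v$ of norm one in $L^{3/2}(T)$ which annihilates these gradients and satisfies $\int\mathbf v\cdot\nabla\theta=m(T)^{1/3}$. Extended by zero, it is a field in $T$. Rescaled to unit flux, it has $E(\mathbf v)=m(T)^{-1/2}$. ∎

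**Lemma 9.2.** *For a nontrivial knot, $\mathcal E(K)\le C\,\mathrm{cr}(K)$.*

*Proof.* Triangulate each face of a minimal diagram by a zigzag, and subdivide barycentrically a fixed number of times. This places the diagram in the 1-skeleton of a triangulated sphere with at most $C\,\mathrm{cr}(K)$ vertices, all of bounded valence.

By Koebe's theorem, this triangulation is the tangency pattern of a circle packing. Put the point at infinity in an interstice several steps away from the diagram, and join the centers of tangent circles by segments. The Ring Lemma of Rodin and Sullivan (1987) says that the circles surrounding a given circle have radii at least a fixed multiple of its radius, depending only on their number. So all triangles near the diagram have bounded shape.

Raise each overcrossing vertex by a fixed multiple of the local radius. We obtain a polygon of type $K$ with at most $C\,\mathrm{cr}(K)$ edges. Adjacent edges have comparable lengths and meet at angles bounded below. The distance from an edge to any non-adjacent edge is at least a fixed multiple of its length.

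Let $r_i$ be the length of the edge leaving the $i$-th vertex. For $u$ in the unit ball, move that vertex by $\varepsilon r_iu$. If $\varepsilon$ is a sufficiently small universal constant, all the resulting polygons lie in one tube of type $K$ and have degree one in it.

Average these polygons over $u$, as 1-currents. The result is a field of unit flux. An edge of length $r$ contributes a field of size at most $Cr^{-2}$ on a set of volume at most $Cr^3$. These sets have bounded overlap, so each edge contributes at most $C$ to the energy $E$. ∎

*Proof of Theorem 2.4.* The first statement follows from Theorem 2.1 and the two lemmas.

For the second, Lackenby (2004) proved that a hyperbolic link with a prime alternating diagram having $t$ twist regions satisfies
$$\mathrm{Vol}(K)\ge v_3(t-2)/2.$$
If there are no bigons, each crossing is a twist region, so $t\ge\mathrm{cr}(K)\ge4$. Hence $\mathrm{Vol}(K)\ge v_3\,\mathrm{cr}(K)/4$, and the second statement follows from the first. ∎
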